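\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\gh}{\widehat{g}}
\newcommand{\nh}{\widehat{\nabla}}
\newcommand{\rich}{\widehat{\mathrm{Ric}}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\area}{\mathrm{Area}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\pf}{\par\noindent\textbf{Proof.~}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{proper}[thm]{Properties}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\title{Minimal surfaces in $\HH^2\times\R$ and in three-manifolds,\\
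curvature above a threshold and index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We compare the index of an oriented minimal surface with the part of its curvature which exceeds a fixed threshold. In any three-manifold with bounded geometry, we show that the integral of this part is at most a universal constant times the index. No bound on the area or on the topology is assumed. In $\HH^2\times\R$, the reverse inequality holds with a lower threshold. Hence finite total extrinsic curvature implies finite index, which answers a question of B\'erard and Sa Earp. We also obtain the counterpart of Fischer-Colbrie's theorem in $\HH^2\times\R$: the total curvature of a complete minimal surface is comparable to the sum of its index and of an integral of its angle function.
\end{abstract}

\section{Introduction}\label{S-intro}

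This paper deals with the index and the curvature of an oriented minimal surface $M$ immersed in a three-manifold, and particularly in $\HH^2\times\R$. We write $A$ for the second fundamental form and $K$ for the Gauss curvature.

A complete surface in $\R^3$ has finite index if and only if it has finite total curvature (\cite{FC85}), and the two quantities are in fact comparable (\cite{Ty87,CM23}). P.~B\'erard and R.~Sa Earp \cite{BS} took up the same problem in $\HH^2\times\R$. They proved that a complete surface with $\int_M|K|<\infty$ has finite index, and they gave counter-examples to the converse. They left open whether the weaker assumption $\int_M|A|^2<\infty$ suffices (\cite{BS}, remarks after Proposition~4.2). R.~Sa Earp and E.~Toubiana \cite{ST16} later asked whether completeness is needed. We answer both questions and we find the correct converse.

In Section~\ref{S-examp}, we compute some curvature integrals on the catenoids and on the translation invariant surfaces of $\HH^2\times\R$. These examples dictate the form of the statements.

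In Section~\ref{SS-three}, we prove our main estimate (Theorem~\ref{T-lower}). If the ambient manifold has bounded geometry at scale $1$, then
\begin{equation}\label{E-main}
\int_M\Big(|A|^2-\frac{\Lambda}{\sigma^2}\Big)_+\le C\,\ind(M).
\end{equation}
Here $\sigma$ is the minimum of $1$ and of the distance to the boundary of $M$, and $\Lambda$, $C$ are universal constants. For index $0$, this is the curvature estimate for stable surfaces (\cite{Sc83,RST10}), which we use in the proof. Surfaces with bounded index were described in \cite{CKM17,MP24}, with thresholds and scales which depend on the index bound. For closed surfaces, R.~Caniato \cite{Ca26} recently bounded the genus by a constant times the sum of the index and the area, improving on \cite{So19}. By the Gauss--Bonnet formula, this amounts to the inequality $\int_M|A|^2\le C(\ind(M)+\area(M))$. The new features of (\ref{E-main}) are that the threshold does not depend on the index and that the area does not appear. The second feature is essential in $\HH^2\times\R$, where complete minimal surfaces have infinite area.

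In Section~\ref{SS-H2R}, we turn to $\HH^2\times\R$ (Theorem~\ref{T-H2R}). For a complete surface, we show that
$$C^{-1}\int_M\big(|A|^2-\Lambda\big)_+\le\ind(M)\le C\int_M\big(|A|^2-\tfrac15\big)_+ .$$
The second inequality does not require completeness. If $v$ denotes the vertical component of the unit normal, we deduce that
$$\int_M|A|^2\asymp\ind(M)+\int_Mv^2(1-v^2),\qquad \int_M|K|\asymp\ind(M)+\int_Mv^2 ,$$
where $\asymp$ means that each side is at most a universal constant times the other. In particular, $M$ has finite total intrinsic curvature if and only if it has finite index and $v\in L^2(M)$. Earlier work in this direction concerns stable ends with a prescribed asymptotic boundary (\cite{ST15}).

Linear lower bounds for the index usually come from harmonic $1$-forms, following A.~Ros \cite{Ro06}. We use spinors instead, twisted by a line bundle whose curvature is proportional to $|A|^2$ near the points of large curvature. The index theorem provides many zero modes, and a mass term confines them. This device comes from the study of scalar curvature (\cite{GL83,Ce20}). We then pass from spinors to functions by semigroup domination, as in \cite{HSU77,BB90}. The eigenvalue count needed for this step adapts the use of the Gauss map in \cite{Ty87,GY03}.

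In Section~\ref{S-appli}, we bound the area and the total curvature of an intrinsic ball linearly by the index of the double ball (Theorem~\ref{T-local}), and we give some global consequences.

\section{General framework}\label{S-frame}

\subsection{Notations}

The ambient space $(\Mh,\gh)$ is a complete oriented three-manifold whose sectional curvature, curvature tensor and injectivity radius satisfy
\begin{equation}\label{E-bg}
|\widehat{\mathrm{Sec}}|\le1,\qquad|\nh\widehat R|\le1,\qquad\mathrm{inj}(\Mh)\ge1 .
\end{equation}
These conditions hold in $\HH^2\times\R$, $\HH^3$ and $\R^3$, and in any closed manifold after rescaling. They are preserved when $\gh$ is multiplied by a constant $\mu\ge1$. The letter $C$ denotes universal constants, which may change from line to line.

Let $M\looparrowright\Mh$ be a connected oriented minimal surface without boundary, not necessarily complete, with induced metric $g$ and unit normal $N$. Balls $B(x,s)$ and distances are intrinsic, and integrals are taken for the area measure. We let $d_M(x)$ be the supremum of the radii of the compact balls centered at $x$, and we put
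$$\sigma:=\min\{1,d_M\},\qquad q:=\tfrac12|A|^2 .$$
The function $\sigma$ is $1$-Lipschitz, and $\sigma\equiv1$ when $M$ is complete. By minimality $A^2=q\,\mathrm{Id}$. By the Gauss equation, $K^-:=\max\{-K,0\}\le1+q$.

\subsection{Jacobi operator, Index, Area of balls}

The Jacobi operator is $J=-\Delta-|A|^2-\rich(N,N)$, and $\ind(M)$ is the supremum of the numbers of its negative Dirichlet eigenvalues on regular domains $\Omega\Subset M$. Since $|\rich|\le2$, we have
\begin{equation}\label{E-J}
J\le-\Delta+2\sigma^{-2}-2q .
\end{equation}

\begin{proper}\label{P-basic}
We shall use the following facts.
\begin{enumerate}
\item A family of disjoint open subsets of $M$, each with positive index, has at most $\ind(M)$ members.
\item There is a universal constant $c_0$ such that, if $s<\sigma(x)$ and $B(x,s)$ has index $0$, then $|A|(x)\le c_0/s$ (\cite{RST10}, Main Theorem).
\item A Schr\"odinger operator which admits a positive supersolution is non-negative (\cite{FCS80}).
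\end{enumerate}
\end{proper}

The next lemma is a form of the classical Fiala--Hartman inequality.

\begin{lem}\label{L-area}
Let $P\subset M$ be finite, let $V_t=\{d(\cdot,P)<t\}$ and let $R<\min_Pd_M$. Then
$$\area(V_R)\le\pi R^2\,\#P+R\int_0^R\Big(\int_{V_t}K^-\Big)dt .$$
\end{lem}

\pf Follow each unit speed geodesic issuing from $P$ up to the last time $c\le R$ at which it realizes the distance to $P$. The open segments so obtained are disjoint, and they cover $V_R$ up to a null set. Along each of them, the area element $j$ in polar coordinates is positive and satisfies $j''=-Kj$, $j(0)=0$, $j'(0)=1$. Hence $j(t)\le t+\int_0^t(t-s)K^-j\,ds$ and
$$\int_0^cj\,dt\le\frac{R^2}2+\frac12\int_0^c(R-s)^2K^-j\,ds .$$
Integrate over all initial directions, and use $\frac12(R-s)^2\le R\int_s^Rdt$. \qed

\subsection{Sobolev inequalities}

\begin{prop}\label{P-sob}
Let $\omega$ be one of the weights $1+q$, $\sigma^{-2}$, $\sigma^{-2}+q$. For any Lipschitz function $f$ with compact support in $M$,
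\begin{equation}\label{E-sob}
\Big(\int_Mf^2\omega\Big)^{1/2}\le C\int_M\big(|\nabla f|\,\omega^{1/2}+|f|\,\omega\big).
\end{equation}
\end{prop}

\pf We may assume that $f\ge0$. Consider first a surface immersed in a complete manifold whose sectional curvature is bounded above and whose injectivity radius is bounded below. By \cite{HS74}, we have $\|f\|_2\le C\int(|\nabla f|+|\vec H|f)$ whenever the support of $f$ has area at most $v_0$, where $v_0$ and $C$ only depend on these bounds. For a general $f$, apply this to $(f-t)_+$ with $t=\|f\|_1/v_0$, and note that $\|\min\{f,t\}\|_2\le v_0^{-1/2}\|f\|_1$. When the mean curvature $\vec H$ is bounded, we obtain
\begin{equation}\label{E-HS}
\|f\|_2\le C\int(|\nabla f|+f).
\end{equation}
Applied to $M\looparrowright\Mh$, this gives (\ref{E-sob}) for $\omega=1$.

Next, equip the unit tangent bundle $U\Mh$ with the Sasaki metric. Its curvature is bounded in terms of $\widehat R$ and $\nh\widehat R$ (\cite{Ko71}). It fibers over $\Mh$ as a Riemannian submersion with round fibers, so the volume of its unit balls is bounded below. Its injectivity radius is therefore bounded below (\cite{CGT82}).

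The normal $N$ defines an immersion $M\to U\Mh$. Since $A^2=q\,\mathrm{Id}$, this immersion is conformal, with induced metric $(1+q)g$. Take a compactly supported variation with horizontal part $\xi$ and vertical part $\zeta\perp N$. The first variation of the energy is
$$\int_M\sum_i\Big(\langle\nh_{e_i}\xi,e_i\rangle+\big\langle\nh_{e_i}\zeta+\widehat R(\xi,e_i)N,\nh_{e_i}N\big\rangle\Big).$$
The first term integrates to $0$ by minimality. The term in $\zeta$ equals $\pm\int\langle\zeta,\dv A\rangle$, and $|\dv A|\le C$ by the Codazzi equation. The last integrand is at most $C|\xi||A|$ in absolute value. Thus the tension field has norm at most $C(1+|A|)$. The mean curvature vector is the tension field divided by $1+q$, so it is bounded. Inequality (\ref{E-HS}) for the metric $(1+q)g$ is (\ref{E-sob}) for $\omega=1+q$.

Replacing $\gh$ by $\mu\gh$, we get (\ref{E-sob}) for the weights $\mu$ and $\mu+q$, with a constant independent of $\mu\ge1$. Finally, the functions $\zeta_j=(1-|j+\log_2\sigma|)_+$, $j\ge0$, form a partition of unity with overlap at most two. On the support of $\zeta_j$, we have $4^{j-1}\le\sigma^{-2}\le4^{j+1}$ and $|\nabla\zeta_j|\le2/\sigma$. Apply the inequality with $\mu=4^j$ to $\zeta_jf$ and sum over $j$. This gives the two remaining cases. \qed

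\subsection{Counting eigenvalues}

Let $\Omega\Subset M$ be a regular domain. Let $F$ be a Hermitian bundle of rank at most $2$ over $\overline\Omega$, with a metric connection. For bounded measurable functions $b>0$ and $w\ge0$, we consider the compact non-negative operator
$$B_F(b,w):=w^{1/2}\,(\nabla^*\nabla+b)^{-1}\,w^{1/2}\quad\text{on } L^2(\Omega,F),$$
with Dirichlet conditions. We write $B(b,w)$ for the corresponding operator on functions.

\begin{proper}\label{P-BS}
The following facts are classical.
\begin{enumerate}
\item (Birman--Schwinger principle.) The number of negative eigenvalues of $\nabla^*\nabla+b-\lambda w$ equals the number of eigenvalues of $B_F(b,w)$ larger than $1/\lambda$. The eigenvalues of $B_F(b,w)$ do not increase when $b$ increases.
\item (Domination, \cite{HSU77}.) One has $|(\nabla^*\nabla+b)^{-1}\psi|\le(-\Delta+b)^{-1}|\psi|$ pointwise, and likewise for the semigroups. In particular, the kernel of $B_F(b,w)^k$ is bounded in norm by the kernel of $B(b,w)^k$. Taking Hilbert--Schmidt norms,
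$$\tr B_F(b,w)^{2k}\le2\,\tr B(b,w)^{2k},\qquad k\ge1 .$$
\end{enumerate}
\end{proper}

\begin{lem}\label{L-count}
Let $\omega$ be as in Proposition~\ref{P-sob} and let $Z\subset\Omega$ be measurable. The eigenvalues $\mu_j$ of $B_F(\omega,\omega\one_Z)$ satisfy
$$\mu_j\le1,\qquad\sum_j\mu_j^{3/2}\le C\int_Z\omega .$$
Consequently, $\nabla^*\nabla+\omega-\lambda\omega\one_Z$ has at most $C\lambda^{3/2}\int_Z\omega$ negative eigenvalues.
\end{lem}

\pf In this proof, norms and traces refer to the measure with density $\omega$. Let $\cA_F=\omega^{-1}\nabla^*\nabla+1\ge1$, and let $\cA$ be the scalar version. The operator $B_F(\omega,\omega\one_Z)$ is unitarily equivalent to $\one_Z\cA_F^{-1}\one_Z$, so that $\mu_j\le1$.

Inequality (\ref{E-sob}) for $f^2$ gives $\|f\|_4^2\le C\|f\|_2\langle\cA f,f\rangle^{1/2}$. Since $\|f\|_2^3\le\|f\|_1\|f\|_4^2$, we get the Nash inequality $\|f\|_2^4\le C\langle\cA f,f\rangle\|f\|_1^2$. It implies that $\|e^{-t\cA}\|_{2\to\infty}^2\le C/t$ (\cite{Da89}, Theorem~2.4.6). Using domination and $\cA\ge1$, we find
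$$\tr\big(\one_Ze^{-t\cA_F}\one_Z\big)\le2\,\|e^{-t\cA/2}\|_{2\to\infty}^2\int_Z\omega\le\frac Ct\,e^{-t/2}\int_Z\omega .$$
Multiply by $t^{1/2}$ and integrate to obtain $\tr(\one_Z\cA_F^{-3/2}\one_Z)\le C\int_Z\omega$.

Let $\phi_j$ be orthonormal eigensections of $\one_Z\cA_F^{-1}\one_Z$ with $\mu_j>0$. They vanish outside $Z$, and Jensen's inequality gives $\mu_j^{3/2}\le\langle\cA_F^{-3/2}\phi_j,\phi_j\rangle$. Summing over $j$ proves the first statement. The second one follows from Property~\ref{P-BS}~(1). \qed

\section{Examples of minimal surfaces in $\HH^2\times\R$}\label{S-examp}

For a minimal surface in $\HH^2\times\R$, let $v=\gh(N,\partial_t)$. Then (\cite{BS}, Section~4.1)
\begin{equation}\label{E-H2R}
K=-q-v^2,\qquad\rich(N,N)=-(1-v^2),\qquad\Delta v=(1-v^2-2q)\,v .
\end{equation}
Since $\partial_t$ is parallel, $\nabla v$ is, up to sign, the image under $A$ of the tangential part of $\partial_t$. Hence
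\begin{equation}\label{E-dv}
|\nabla v|^2=q\,(1-v^2).
\end{equation}

We consider the catenoids $\cC_a$, $a>0$, and the surfaces $\cM_d$, $d>1$, invariant under hyperbolic translations. They are complete. The former have index $1$ and the latter have index $0$ (\cite{BS}, Theorems~3.5 and 3.8).

\begin{prop}\label{P-examp}
These surfaces have the following properties.
\begin{enumerate}
\item On $\cC_a$,
$$\int|A|^2\ge8\pi,\qquad\int(|A|^2-2)_+\le\frac{8\pi}{\sinh^2a},\qquad\int v^2(1-v^2)\le2\pi^2\sinh a .$$
\item On $\cM_d$, the integral $\int(|A|^2-\lambda)_+$ is infinite for all $\lambda<2(1-d^{-2})$.
\end{enumerate}
\end{prop}

\pf \emph{Assertion 1}. Let $s=\sinh a$ and $y=\sinh\rho\ge s$, where $\rho$ is the distance to the axis. By \cite{BS}, Section~3.2, on each half of $\cC_a$ we have $|A|^2=2s^2(1+y^2)y^{-4}$ and $1-v^2=s^2y^{-2}$. The area element is $y^2(1+y^2)^{-1/2}(y^2-s^2)^{-1/2}\,dy\,d\theta$. Therefore
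$$\int|A|^2\ge8\pi s^2\int_s^\infty\frac{dy}{y^2\sqrt{y^2-s^2}}=8\pi,\qquad
\int(1-v^2)\le4\pi s^2\int_s^\infty\frac{dy}{y\sqrt{y^2-s^2}}=2\pi^2s .$$
Moreover $|A|^2-2\le2/s^2$, and the set $\{|A|^2>2\}$ is contained in $\{y^2<s^2+1\}$, whose area is at most $4\pi$.

\emph{Assertion 2}. The surface $\cM_d$ is vertical along an equidistant curve at distance $a$ from a geodesic, where $\cosh a=d$. Its principal curvatures there are $\pm\tanh a$ (\cite{BS}, Section~3.4), so that $|A|^2=2(1-d^{-2})$. The assertion follows by translation invariance. \qed

\section{Index and total curvature}\label{S-index}

\subsection{Three-manifolds with bounded geometry, $M^2\looparrowright\Mh^3$}\label{SS-three}

\begin{thm}\label{T-lower}
There exist universal constants $\Lambda$ and $C$ with the following property. Let $M\looparrowright\Mh$ be an oriented minimal immersion with finite index $I$, where $\Mh$ satisfies (\ref{E-bg}).
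\begin{enumerate}
\item There is a union $U$ of at most $2I$ balls $B(p,r_p)$, $r_p\le\sigma(p)/4$, such that
$$|A|^2\le\Lambda\sigma^{-2}\ \text{ on } M\setminus U\qquad\text{and}\qquad\int_U\big(|A|^2+\sigma^{-2}\big)\le C\,I .$$
\item In particular, $\int_M(|A|^2-\Lambda\sigma^{-2})_+\le C\,I$.
\end{enumerate}
\end{thm}

The reverse inequality holds, with another threshold, in the presence of a spectral gap.

\begin{thm}\label{T-upper}
Let $M\looparrowright\Mh$ be an oriented minimal immersion, where $\Mh$ satisfies (\ref{E-bg}). Assume that $-\Delta-\rich(N,N)\ge\lambda_0>0$ on compactly supported functions. Then, for $0<\lambda<\lambda_0$,
$$\ind(M)\le C(\lambda,\lambda_0)\int_M\big(|A|^2-\lambda\big)_+ .$$
\end{thm}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item In both theorems, $M$ need not be complete, proper or embedded.
\item The existence of the balls in Theorem~\ref{T-lower} is a standard consequence of Properties~\ref{P-basic}. The content of the theorem is the integral bound.
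\item We make no attempt to compute the constants, and we do not treat one-sided surfaces.
\end{enumerate}

\noindent\textbf{Proof of Theorem \ref{T-upper}.}~ Let $\lambda'=(\lambda+\lambda_0)/2$, $Z=\{|A|^2>\lambda'\}$ and $\omega=1+q$. Choose $\varepsilon\in\,]0,1[$ such that
$$\kappa:=(1-\varepsilon)\lambda_0-2\varepsilon\ge\lambda'+\varepsilon(1+\lambda'/2).$$
The assumption and the bound $\rich\le2$ give $J\ge-\varepsilon\Delta+\kappa-2q$. The potential $\kappa-2q$ is at least $\varepsilon\omega$ outside $Z$, and at least $-2\omega$ on $Z$. Hence
$$J\ge\varepsilon\big(-\Delta+\omega-(1+2/\varepsilon)\,\omega\one_Z\big).$$
By Lemma~\ref{L-count}, the index of any domain $\Omega\Subset M$ is at most $C(1+2/\varepsilon)^{3/2}\int_Z\omega$. On $Z$, we have $\omega\le C(\lambda,\lambda_0)(|A|^2-\lambda)$. \qed

\noindent\textbf{Proof of Theorem \ref{T-lower}.}~ We put
$$\Lambda=(24c_0)^2,\qquad L=3+2\Lambda,\qquad\omega=\sigma^{-2}+q .$$
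We also introduce a number $r\in\,]0,1/8]$, to be fixed in Claim~4. Until then, the constants $C$ do not depend on $r$.

\medskip\noindent\emph{Claim 1}. There are a set $P\subset M$ with $\#P\le2I$, and powers of two $\sigma_p\in\,]\sigma(p)/2,\sigma(p)]$, $p\in P$, such that the sets $U_t=\bigcup_{p\in P}B(p,t\sigma_p)$ satisfy
\begin{equation}\label{E-out}
|A|\le\frac{6c_0}{r\sigma}\ \text{ outside } U_r,\qquad|A|^2\le\frac\Lambda{\sigma^2}\ \text{ outside } U_{1/4}.
\end{equation}

For $0<s\le1/24$, let $S_s=\{|A|\sigma>c_0/s\}$. If $x\in S_s$, the ball $B(x,s\sigma(x))$ has positive index by Property~\ref{P-basic}~(2). A maximal disjoint family of such balls has at most $I$ members. For each $x\in S_s$, one of their centers $p$ satisfies
$$d(x,p)<s\sigma(x)+s\sigma(p)\le2s\sigma(p)+s\,d(x,p).$$
Hence $d(x,p)<3s\sigma(p)<6s\sigma_p$. Take for $P$ the union of the sets of centers obtained for $s=r/6$ and for $s=1/24$. This proves the claim.

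If $P$ is empty, the theorem is proved, so we assume that it is not. The set $U_{1/2}$ is relatively compact, and
\begin{equation}\label{E-comp}
\tfrac12\sigma_p\le\sigma\le\tfrac52\sigma_p\quad\text{on } B(p,\sigma_p/2).
\end{equation}
We let $T=\int_{U_r}q$. Our goal is to prove that $T\le CI$.

\medskip\noindent\emph{Claim 2}. There is a constant $C(r)$, depending only on $r$, such that
\begin{equation}\label{E-growth}
\int_{U_{2r}}\sigma^{-2}\le Cr^2(I+T),\qquad\int_{U_{1/4}}\omega\le C(r)(I+T).
\end{equation}

Let $\Theta(t)=\int_{U_t}\sigma^{-2}$ for $t\le1/4$. Let $P_j=\{p\in P\mid\sigma_p=2^{-j}\}$ and $U^j_t=\{d(\cdot,P_j)<2^{-j}t\}$. Lemma~\ref{L-area} gives
$$4^j\area(U_t^j)\le\pi t^2\,\#P_j+t\int_0^t\Big(\int_{U_s^j}K^-\Big)ds .$$
By (\ref{E-comp}), we have $\sigma^{-2}\le4^{j+1}$ on $U_t^j$, and a point belongs to $U_t^j$ for at most three values of $j$. By (\ref{E-out}),
\begin{equation}\label{E-omega}
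\int_{U_s}K^-\le\int_{U_s}\omega\le T+Cr^{-2}\Theta(s).
\end{equation}
Summing over $j$, we obtain $\Theta(t)\le Ct^2(I+T)+Cr^{-2}t\int_0^t\Theta(s)\,ds$. Gronwall's lemma yields
$$\Theta(t)\le Ct^2(I+T)\exp(Ct^2/r^2).$$
The claim follows by taking $t=2r$, and then $t=1/4$ together with (\ref{E-omega}).

\medskip
We now fix a regular domain $\Omega\Subset M$ which contains $\overline{U_{1/2}}$.

\medskip\noindent\emph{Claim 3}. There are a Hermitian bundle $F$ of rank $2$ over $\overline\Omega$, with a metric connection, and a subspace $\cH\subset H_0^1(\Omega,F)$ of dimension at least $T/4\pi-2I$, such that for all $\varphi\in\cH$,
\begin{equation}\label{E-modes}
\int_\Omega|\nabla\varphi|^2+\Big(\frac{2(L+1)}{3\sigma^2}-q-\frac C{r\sigma^2}\one_{U_{2r}}\Big)|\varphi|^2\le0 .
\end{equation}

\emph{The line bundle.} Embed $\overline\Omega$ isometrically in a closed oriented Riemannian surface $\Sigma$, for instance in the double of a larger domain. The set $U_r$ has at most $2I$ components $O$. On each of them, choose $\nu\in C_0^\infty(O)$ such that
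$$0\le\nu\le\frac q2,\qquad n_O:=\frac1{2\pi}\int_O\nu\ \text{ is an integer},\qquad n_O\ge\frac1{4\pi}\int_Oq-1 .$$
One can take $\nu=\chi q/2$ for a suitable cut-off function $\chi$. The sum $n=\sum n_O$ is at least $T/4\pi-2I$.

There is a Hermitian line bundle $E\to\Sigma$ of degree $n$, with a connection whose curvature has density $\nu$, and with a parallel unit section outside a compact subset of $U_r$. Indeed, start with a bundle and a connection which are trivial outside one small disk in each $O$, with degree $n_O$ over that disk. Since $O$ is connected, two compactly supported $2$-forms on $O$ with the same integral differ by the differential of a compactly supported $1$-form. Use this $1$-form to correct the connection. From now on, the parallel section identifies $E$ with the trivial bundle near $\Sigma\setminus U_r$.

\emph{The mass.} Choose smooth functions $\chi_1,\chi_2$ on $\Sigma$ with $\chi_1^2+\chi_2^2=1$, with $\chi_1$ compactly supported in $\Omega$ and equal to $1$ near $\overline{U_{1/2}}$. Choose $\delta>0$ such that $\delta\le\min_{\overline\Omega}\sigma$ and $|\nabla\chi_1|^2+|\nabla\chi_2|^2\le\delta^{-2}$. On $U_{1/2}$, define
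$$\tau=\max\Big\{\delta,\ \max_{p\in P}\big(\tfrac12\sigma_p-d(\cdot,p)\big)\Big\},\qquad
\eta=\min\Big\{1,\ \min_{p\in P}\Big(\frac{d(\cdot,p)}{r\sigma_p}-1\Big)_+\Big\}.$$
Extend these functions to $\Sigma$ by the constants $\delta$ and $1$. They are Lipschitz, with the following properties.
\begin{itemize}
\item We have $|\nabla\tau|\le1$ everywhere, $\tau\le\sigma$ on $\Omega$, and $\tau\ge\sigma/10$ on $U_{1/4}$.
\item We have $\eta=0$ on $U_r$, $\eta=1$ outside $U_{2r}$, and $|\nabla\eta|\le3/(r\sigma)$ on $U_{2r}$.
\end{itemize}
Let $m_0>1$ be the solution of $m_0^2-m_0-\frac32=\frac23(L+1)$, and put $m=m_0\eta/\tau$. Outside $U_{2r}$, we have $m^2-|\nabla m|\ge(m_0^2-m_0)\tau^{-2}$. On $U_{2r}$, we have $|\nabla m|\le C/(r\sigma^2)$ and $\tau^{-2}\le100\sigma^{-2}$. Therefore
\begin{equation}\label{E-mass}
m^2-|\nabla m|-\tau^{-2}\ge\frac{m_0^2-m_0-1}{\sigma^2}-\frac C{r\sigma^2}\one_{U_{2r}}\quad\text{on }\Omega .
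\end{equation}

\emph{The operator.} Choose a spin structure on $\Sigma$, with half-spinor bundles $S^\pm$ and Dirac operator $D$. Let $D_E$ be the Dirac operator twisted by $E$. By the Riemann--Roch theorem, $D:S^-\to S^+$ has Fredholm index $0$ and, with the appropriate labeling of $S^\pm$, the operator $D_E:S^+\otimes E\to S^-\otimes E$ has Fredholm index $n$. On the sections $\varphi=(\phi,\psi)$ of $F:=(S^+\otimes E)\oplus S^-$, define
$$\cD(\phi,\psi)=\big(D_E\phi+m\psi,\ D\psi-m\phi\big).$$
This makes sense because $m$ vanishes on $U_r$. The terms in $m$ are a compact perturbation from $H^1$ to $L^2$, so that $\dim\ker\cD\ge n$.

Near the support of $m$, the operators $D_E$ and $D$ coincide. Since $D$ is symmetric and $D(m\psi)=mD\psi+\nabla m\cdot\psi$, the cross terms in $\|\cD\varphi\|^2$ add up to $2\,\mathrm{Re}\int\langle\phi,\nabla m\cdot\psi\rangle$. Thus, for any $\varphi\in H^1(\Sigma,F)$,
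\begin{equation}\label{E-square}
\|\cD\varphi\|^2\ge\|D_E\phi\|^2+\|D\psi\|^2+\int_\Sigma\big(m^2-|\nabla m|\big)|\varphi|^2 .
\end{equation}
The Lichnerowicz formulas read $D^2=\nabla^*\nabla+K/2$, and $D_E^2=\nabla^*\nabla+K/2\mp\nu$ on $S^\pm\otimes E$. On $\Omega$, we have $K/2-\nu\ge-\frac12\sigma^{-2}-q$. Hence, if $\varphi$ is supported in $\Omega$,
\begin{equation}\label{E-lich}
\|D_E\phi\|^2+\|D\psi\|^2\ge\int_\Omega|\nabla\varphi|^2-\big(\tfrac12\sigma^{-2}+q\big)|\varphi|^2 .
\end{equation}

\emph{The localization.} Let $\Psi\in\ker\cD$, $\varphi=\chi_1\Psi$ and $\varphi'=\chi_2\Psi$. Since $\cD(\chi_i\Psi)=\nabla\chi_i\cdot\Psi$,
$$\|\cD\varphi\|^2+\|\cD\varphi'\|^2\le\delta^{-2}\int_{\Sigma\setminus U_{1/2}}\big(|\varphi|^2+|\varphi'|^2\big).$$
Outside $U_{1/2}$, we have $\tau=\delta$ and $m=m_0/\delta$. By (\ref{E-square}), $\|\cD\varphi'\|^2\ge m_0^2\delta^{-2}\|\varphi'\|^2$. It follows that
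$$\|\cD\varphi\|^2+(m_0^2-1)\,\delta^{-2}\|\varphi'\|^2\le\int_\Omega\tau^{-2}|\varphi|^2 .$$
In particular, the map $\Psi\mapsto\varphi$ is injective. Let $\cH$ be its image. The last inequality, together with (\ref{E-mass}), (\ref{E-square}) and (\ref{E-lich}), gives (\ref{E-modes}). This proves the claim.

\medskip\noindent\emph{Claim 4}. Let $V=L\sigma^{-2}-\frac32q$. For a suitable universal value of $r$, the operator $\nabla^*\nabla+V$ on $F$ has at least $T/8\pi-3I$ negative Dirichlet eigenvalues in $\Omega$.

The left-hand side of (\ref{E-modes}) equals
$$\frac23\int_\Omega\big(|\nabla\varphi|^2+V|\varphi|^2\big)+\frac13\int_\Omega\sigma^{-2}|\varphi|^2+\frac13\int_\Omega\Big(|\nabla\varphi|^2+\sigma^{-2}\Big(1-\frac{3C}r\one_{U_{2r}}\Big)|\varphi|^2\Big).$$
Apply Lemma~\ref{L-count} with the weight $\sigma^{-2}$, and use (\ref{E-growth}). The last integral is non-negative on a subspace of $H^1_0(\Omega,F)$ whose codimension is at most
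$$Cr^{-3/2}\int_{U_{2r}}\sigma^{-2}\le C\,r^{1/2}(I+T).$$
On the intersection of this subspace with $\cH$, the first integral is negative definite. We fix $r$ so that $Cr^{1/2}\le1/8\pi$, and the claim follows. From now on, $C(r)$ is a universal constant.

\medskip\noindent\emph{Claim 5}. We have $T\le CI$.

Let $w=\omega\one_{U_{1/4}}$ and $b=V+\frac52w$. Then
\begin{equation}\label{E-b}
b\ge\omega,\qquad b-\tfrac52w=V,\qquad b-3w\ge2\sigma^{-2}-2q .
\end{equation}
The first inequality is clear on $U_{1/4}$. Outside $U_{1/4}$, it follows from (\ref{E-out}) and from $L\ge1+\frac54\Lambda$. The last inequality holds because $L\ge\frac52$.

Consider $B_F=B_F(b,w)$ and the scalar operator $B=B(b,w)$. By (\ref{E-b}) and Property~\ref{P-BS}~(1), we have three facts.
\begin{itemize}
\item By Claim~4, $B_F$ has at least $T/8\pi-3I$ eigenvalues larger than $2/5$.
\item By (\ref{E-J}), $B$ has at most $I$ eigenvalues larger than $1/3$.
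\item By Lemma~\ref{L-count} and (\ref{E-growth}), the eigenvalues of $B$ are at most $1$, and $\tr B^2\le C(I+T)$.
\end{itemize}
For any integer $k\ge1$, Property~\ref{P-BS}~(2) now gives
$$\Big(\frac T{8\pi}-3I\Big)\Big(\frac25\Big)^{2k}\le\tr B_F^{2k}\le2\,\tr B^{2k}\le2I+C\Big(\frac13\Big)^{2k}(I+T).$$
In other words,
$$\frac T{8\pi}\le3I+2\Big(\frac52\Big)^{2k}I+C\Big(\frac56\Big)^{2k}(I+T).$$
Choose $k$ so that $C(5/6)^{2k}\le1/16\pi$. Since $T$ is finite, the claim follows.

\medskip
By Claims 2 and 5, $\int_{U_{1/4}}\omega\le CI$. Together with (\ref{E-out}), this proves Assertion~1 with $U=U_{1/4}$. Assertion~2 is an immediate consequence. \qed

\subsection{The product space, $M^2\looparrowright\HH^2\times\R$}\label{SS-H2R}

\begin{thm}\label{T-H2R}
Let $M\looparrowright\HH^2\times\R$ be an oriented minimal immersion, and let $v$ be the vertical component of its unit normal. The following assertions hold with universal constants, infinite values being allowed.
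\begin{enumerate}
\item We have
$$\ind(M)\le C\int_M\big(|A|^2-\tfrac15\big)_+ .$$
In particular, if $\int_M|A|^2$ is finite, then $M$ has finite index.
\item If $M$ is complete, then $\int_M(|A|^2-\Lambda)_+\le C\,\ind(M)$.
\item If $M$ is complete, then
$$C^{-1}\int_M|A|^2\le\ind(M)+\int_Mv^2(1-v^2)\le C\int_M|A|^2 .$$
\item If $M$ is complete, then
$$C^{-1}\int_M|K|\le\ind(M)+\int_Mv^2\le C\int_M|K| .$$
\end{enumerate}
\end{thm}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item Assertion 1 answers the question in \cite{BS}. Since $|A|^2\le2|K|$ and completeness is not assumed, it also answers the question in \cite{ST16}.
\item The thresholds in Assertions 1 and 2 cannot be taken equal. By Proposition~\ref{P-examp}, the catenoids with $a\to\infty$ show that the first one must be less than $2$. The surfaces $\cM_d$ with $d\to\infty$ show that the second one must be at least $2$.
\item Neither of the two middle terms can be omitted in Assertion 3. This is shown by the surfaces $\cM_d$ and by the catenoids with $a\to0$.
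\item Assertion 3 is specific to dimension two. Let $S\subset\HH^3$ be a complete area minimizing surface which is not totally geodesic (\cite{An82}). Then $S\times\R\subset\HH^3\times\R$ is stable and $v\equiv0$, but its total curvature is infinite.
\end{enumerate}

\pf \emph{Assertion 1}. Let $\beta$ be a Busemann function of $\HH^2$, viewed as a function on $\HH^2\times\R$. Its Hessian is $\theta\otimes\theta$, where $\theta$ is the unit horizontal $1$-form along the horocycles. By minimality, $\Delta\beta=1-\theta(N)^2\ge v^2$ on $M$, and $|\nabla\beta|\le1$. For $u=e^{-\beta/2}$, this gives
$$\frac{-\Delta u+(1-v^2)u}u=\frac12\Delta\beta-\frac14|\nabla\beta|^2+1-v^2\ge\frac34-\frac{v^2}2\ge\frac14 .$$
By (\ref{E-H2R}) and Property~\ref{P-basic}~(3), Theorem~\ref{T-upper} applies with $\lambda_0=1/4$ and $\lambda=1/5$.

\medskip\noindent\emph{Assertion 2} is Theorem~\ref{T-lower} with $\sigma\equiv1$.

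\medskip\noindent\emph{Assertion 3}. Put $e=v^2(1-v^2)\le1/4$. For any polynomial $h$, Equations (\ref{E-H2R}) and (\ref{E-dv}) give
$$\dv\big(h(v)\nabla v\big)=q\,\frac d{dv}\big[(1-v^2)h(v)\big]+v(1-v^2)h(v).$$
We apply this to $X_1=v\nabla v$ and to $X_2=v(1-\frac32v^2)\nabla v$, and we find
$$\dv X_1=q(1-3v^2)+e,\qquad\dv X_2=q\big(1-\tfrac{15}2e\big)+e\big(1-\tfrac32v^2\big).$$
Hence
\begin{equation}\label{E-two}
e\le2q+\dv X_1,\qquad q\le\tfrac{15}2qe+\tfrac12e+\dv X_2,\qquad|X_i|\le\sqrt{qe}.
\end{equation}
Since $M$ is complete, there are compactly supported functions $0\le\chi_\varepsilon\le1$, with $|\nabla\chi_\varepsilon|\le\varepsilon$, which tend to $1$ as $\varepsilon\to0$. An integration by parts bounds $|\int\chi_\varepsilon^2\,\dv X_i|$ by each of the quantities
$$\varepsilon\int\chi_\varepsilon^2e+\varepsilon\int q\qquad\text{and}\qquad\varepsilon\int\chi_\varepsilon^2q+\varepsilon\int e .$$

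Assume that $\int q<\infty$. Multiply the first inequality in (\ref{E-two}) by $\chi_\varepsilon^2$, integrate and let $\varepsilon\to0$. We get $\int e\le\int|A|^2$. With Assertion~1, this proves the right-hand inequality.

Assume that $\int e<\infty$. The second inequality in (\ref{E-two}) gives in the same way
$$\int|A|^2\le\frac{15}2\int|A|^2e+\int e\le\frac{15}8\int\big(|A|^2-\Lambda\big)_++\Big(\frac{15}2\Lambda+1\Big)\int e .$$
With Assertion~2, this proves the left-hand inequality.

\medskip\noindent\emph{Assertion 4} follows from Assertion~3, since $|K|=\frac12|A|^2+v^2$ and $e\le v^2$. \qed

\section{Applications}\label{S-appli}

We first derive a local estimate. For stable surfaces, bounds of this type go back to \cite{Po81,Sc83}.

\begin{thm}\label{T-local}
Let $M\looparrowright\Mh$ be an oriented minimal immersion, where $\Mh$ satisfies (\ref{E-bg}). For $x\in M$ and $0<R\le\sigma(x)$,
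$$\frac{\area\big(B(x,R/2)\big)}{R^2}+\int_{B(x,R/2)}|A|^2\le C\,\Big(1+\ind\big(B(x,R)\big)\Big).$$
\end{thm}

\pf Let $I$ be the index of $B(x,R)$, which we may assume to be finite. Apply Theorem~\ref{T-lower} to the surface $B(x,R)$, whose function $\sigma$ is at least $R/2$ on $B(x,R/2)$. Writing $\alpha(t)=\area(B(x,t))$, we find for $t\le R/2$,
$$\int_{B(x,t)}K^-\le\int_{B(x,t)}(1+q)\le CI+CR^{-2}\alpha(t).$$
Lemma~\ref{L-area} gives $\alpha(t)\le CR^2(1+I)+CR^{-1}\int_0^t\alpha$. By Gronwall's lemma, $\alpha(R/2)\le CR^2(1+I)$. The bound on the total curvature then follows from the displayed inequality. \qed

\begin{cor}\label{C-global}
Let $M$ be an oriented minimal surface.
\begin{enumerate}
\item If $M\looparrowright\R^3$, then $\int_M(|A|^2-\Lambda d_M^{-2})_+\le C\,\ind(M)$.
\item If $M$ is closed and $\Mh$ satisfies (\ref{E-bg}), then $\mathrm{genus}(M)\le1+C(\ind(M)+\area(M))$.
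\item If $M$ is complete, and if $\Mh$ satisfies (\ref{E-bg}) and $\rich\le-\lambda_0<0$, for instance if $\Mh=\HH^3$, then
$$C^{-1}\int_M\big(|A|^2-\Lambda\big)_+\le\ind(M)\le C(\lambda_0)\int_M\big(|A|^2-\tfrac12\lambda_0\big)_+ .$$
\item If $M\looparrowright\HH^2\times\R$ is complete, with finite index and $v\in L^2(M)$, then $M$ is conformally a compact surface with finitely many punctures, and
$$b_1(M)\le1+C\Big(\ind(M)+\int_Mv^2\Big).$$
\end{enumerate}
\end{cor}

\pf For Assertion 1, apply Theorem~\ref{T-lower} to the dilated surfaces $\varepsilon M$ and let $\varepsilon\to0$. Assertion 2 follows from Theorem~\ref{T-lower} and the Gauss--Bonnet formula. Assertion 3 combines Theorems~\ref{T-lower} and \ref{T-upper}. For Assertion 4, Theorem~\ref{T-H2R} shows that $\int_M|K|$ is finite. Huber's theorem \cite{Hu57} then gives the conformal type, and the Cohn-Vossen inequality gives $2\pi(b_1(M)-1)\le\int_M|K|$. \qed

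\noindent\textbf{Remark.} For complete surfaces, Assertion 1 is the lower bound of \cite{CM23}, without its explicit constant. Assertion 2 is the oriented case of the theorem of \cite{Ca26} quoted in the introduction. Both are therefore particular cases of (\ref{E-main}).

\begin{thebibliography}{99}

\bibitem{An82} M.~T. Anderson.
Complete minimal varieties in hyperbolic space.
{\em Invent. Math.}, 69:477--494, 1982.

\bibitem{BB90} P. B\'erard and G. Besson.
Number of bound states and estimates on some geometric invariants.
{\em J. Funct. Anal.}, 94:375--396, 1990.

\bibitem{BS} P. B\'erard and R. Sa Earp.
Minimal hypersurfaces in $\HH^n\times\R$, total curvature and index.
{\em arXiv:0808.3838}, version of November 2009.

\bibitem{Ca26} R. Caniato.
Topology, Morse index, and area of minimal surfaces in three-manifolds.
{\em arXiv:2609.32001}, 2026.

\bibitem{Ce20} S. Cecchini.
A long neck principle for Riemannian spin manifolds with positive scalar curvature.
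{\em Geom. Funct. Anal.}, 30:1183--1223, 2020.

\bibitem{CGT82} J. Cheeger, M. Gromov, and M. Taylor.
Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds.
{\em J. Differential Geom.}, 17:15--53, 1982.

\bibitem{CKM17} O. Chodosh, D. Ketover, and D. Maximo.
Minimal hypersurfaces with bounded index.
{\em Invent. Math.}, 209:617--664, 2017.

\bibitem{CM23} O. Chodosh and D. Maximo.
On the topology and index of minimal surfaces II.
{\em J. Differential Geom.}, 123:431--459, 2023.

\bibitem{Da89} E.~B. Davies.
{\em Heat kernels and spectral theory}.
Cambridge University Press, 1989.

\bibitem{FC85} D. Fischer-Colbrie.
On complete minimal surfaces with finite Morse index in three-manifolds.
{\em Invent. Math.}, 82:121--132, 1985.

\bibitem{FCS80} D. Fischer-Colbrie and R. Schoen.
The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature.
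{\em Comm. Pure Appl. Math.}, 33:199--211, 1980.

\bibitem{GY03} A. Grigor'yan and S.-T. Yau.
Isoperimetric properties of higher eigenvalues of elliptic operators.
{\em Amer. J. Math.}, 125:893--940, 2003.

\bibitem{GL83} M. Gromov and H.~B. Lawson, Jr.
Positive scalar curvature and the Dirac operator on complete Riemannian manifolds.
{\em Publ. Math. IH\'ES}, 58:83--196, 1983.

\bibitem{HSU77} H. Hess, R. Schrader, and D.~A. Uhlenbrock.
Domination of semigroups and generalization of Kato's inequality.
{\em Duke Math. J.}, 44:893--904, 1977.

\bibitem{HS74} D. Hoffman and J. Spruck.
Sobolev and isoperimetric inequalities for Riemannian submanifolds.
{\em Comm. Pure Appl. Math.}, 27:715--727, 1974. Correction, 28:765--766, 1975.

\bibitem{Hu57} A. Huber.
On subharmonic functions and differential geometry in the large.
{\em Comment. Math. Helv.}, 32:13--72, 1957.

\bibitem{Ko71} O. Kowalski.
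Curvature of the induced Riemannian metric on the tangent bundle of a Riemannian manifold.
{\em J. Reine Angew. Math.}, 250:124--129, 1971.

\bibitem{MP24} W.~H. Meeks III and J. P\'erez.
Hierarchy structures in finite index CMC surfaces.
{\em Adv. Calc. Var.}, 17, 2024.

\bibitem{Po81} A.~V. Pogorelov.
On the stability of minimal surfaces.
{\em Soviet Math. Dokl.}, 24:274--276, 1981.

\bibitem{Ro06} A. Ros.
One-sided complete stable minimal surfaces.
{\em J. Differential Geom.}, 74:69--92, 2006.

\bibitem{RST10} H. Rosenberg, R. Souam, and E. Toubiana.
General curvature estimates for stable $H$-surfaces in $3$-manifolds and applications.
{\em J. Differential Geom.}, 84:623--648, 2010.

\bibitem{ST15} R. Sa Earp and E. Toubiana.
A minimal stable vertical planar end in $\HH^2\times\R$ has finite total curvature.
{\em J. London Math. Soc.}, 92:712--723, 2015.

\bibitem{ST16} R. Sa Earp and E. Toubiana.
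Concentration of total curvature of minimal surfaces in $\HH^2\times\R$.
{\em arXiv:1603.03335}, 2016.

\bibitem{Sc83} R. Schoen.
Estimates for stable minimal surfaces in three-dimensional manifolds.
In {\em Seminar on minimal submanifolds}, Ann. of Math. Stud. 103, pages 111--126, 1983.

\bibitem{So19} A. Song.
Morse index, Betti numbers and singular set of bounded area minimal hypersurfaces.
{\em arXiv:1911.09166}, 2019.

\bibitem{Ty87} J. Tysk.
Eigenvalue estimates with applications to minimal surfaces.
{\em Pacific J. Math.}, 128:361--366, 1987.

\end{thebibliography}

\end{document}
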